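\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{MT}[1]{\bigskip\noindent{\bf Theorem #1}\ \begin{em}}{\end{em}\bigskip}
\newenvironment{remark}{\medskip\noindent{\bf Remark.}}{\medskip}
\newenvironment{definition}{\medskip\noindent{\bf Definition.}}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof:}}{\hfill$\Box$\bigskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\smallskip}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\M}{\mathbf M}

\begin{document}

\begin{center}
{\Large\bf Sparseness of the Mandelbrot Set\\ at the Feigenbaum and Fibonacci Points}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
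\end{center}

\begin{abstract}
We study the area of the Mandelbrot set near points where it is hairy. At every infinitely renormalizable parameter of bounded type, both the Mandelbrot set and its complement occupy a definite proportion of every small disc. This is so even when the Julia set has positive area. At a Feigenbaum point of stationary type, the magnifications converge in measure to an everywhere dense set whose complement has positive area. At the Fibonacci point the density is zero.
\end{abstract}

This paper asks how much room the Mandelbrot set $\M$ takes up near a recurrent parameter. One expects $\M$ near $c$ to resemble the Julia set of $f_c(z)=z^2+c$ near its critical value, and Tan Lei \cite{T} proved this at Misiurewicz points. At Feigenbaum points, Milnor \cite{Mi} observed that successive magnifications of $\M$ grow more and more hair. McMullen \cite{McM} proved that the magnified Julia sets fill the plane densely, and Lyubich \cite{L1} proved the same for $\M$. Wenstrom \cite{W} obtained hairiness of $\M$ at the Fibonacci point, which is not renormalizable.

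These theorems concern the Hausdorff metric, which cannot tell a thin dense set from the whole plane. Milnor also considered self-similarity in the sense of measure, and his pictures suggest a limit that is dense but far from solid. In the dynamical plane, the question of area was analyzed by Avila and Lyubich \cite{AL1,AL2}. Some Feigenbaum Julia sets have zero area and others have positive area. In the second case, the proportion of points at the $n$-th renormalization scale that never come back to that scale tends to zero. The resemblance between the two planes would then suggest that $\M$ has density one. We show that this never happens.

\begin{MT}{A: (Sparseness)}
Let $c_0$ be infinitely renormalizable of bounded type. There is $\eta>0$ such that for all $0<r<1$,
\[ \eta\le \frac{\area(\M\cap B(c_0,r))}{\pi r^2}\le 1-\eta. \]
\end{MT}

When the combinatorics is stationary, there is an actual limit. Let $\lambda$ be the universal parameter scaling factor.

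\begin{MT}{B: (The limit set)}
Let $c_0$ be infinitely renormalizable of stationary type.\\
1. The sets $\lambda^n(\M-c_0)$ converge in measure on bounded sets to a set $\M_\infty$ with $\lambda\M_\infty=\M_\infty$.\\
2. Every disc meets $\M_\infty$ in positive area.\\
3. Every disc is either contained in $\M_\infty$ or meets its complement in positive area. The second alternative holds for all discs about $0$.
\end{MT}

\begin{MT}{C: (The Fibonacci point)}
The Mandelbrot set has Lebesgue density zero at the Fibonacci parameter.
\end{MT}

\begin{remark}
Parts 1 and 2 of Theorem B, and the lower bound in Theorem A, follow quickly from \cite{L1}. The substance is in the positive area of the complement. We get it from a parameter exclusion of the kind used by Shishikura \cite{Sh}, Lyubich \cite{L2} and Avila, Lyubich and Shen \cite{ALS}. The idea of making moduli grow by discarding short itineraries comes from \cite{ALS}. The new difficulty is uniformity. A critical orbit leaving the $n$-th scale can return through all the larger scales, and these returns must be controlled independently of $n$. Our solution needs bounded combinatorics. We obtain no numerical value of $\eta$, and nothing for unbounded type or for neutral parameters.
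\end{remark}

Section 1 collects the known results that we use. Section 2 bounds the area of $\M$ in a parapuzzle piece with a large modulus. Sections 3 and 4 study the dynamics near a Misiurewicz point of the $n$-th scale and produce a holomorphic motion with uniform size. Theorems A, B and C are proved in Sections 5, 6 and 7.

\section{Introductory Material}

We write $K_c$ for the filled Julia set of $f_c$, and $c_k(c)=f_c^k(0)$. A compact forward invariant set is {\it hyperbolic} if some iterate expands uniformly on it. A domain $V$ is {\it nice} if no forward image of $\partial V$ meets $V$. Suppose $V\ni0$ is bounded, simply connected and nice. The first return map to $V$ sends each component of its domain onto $V$. The degree is two on the component containing $0$, if there is one, and it is one on the others. These {\it return domains} are again nice.

\begin{theorem}{\bf (Shishikura \cite{Sh}, Lyubich \cite{L2})}\label{Shi}
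Almost every $c\in\M$ is hyperbolic or infinitely renormalizable.
\end{theorem}

\begin{theorem}{\bf (Levin and Przytycki \cite{LP})}\label{LP}
If $f_c$ is infinitely renormalizable, then the intersection of its cycles of small Julia sets contains no hyperbolic set.
\end{theorem}

A priori bounds for bounded type are due to Sullivan \cite{S} for real maps, to Kahn \cite{K} for primitive combinatorics, and to Dudko and Lyubich \cite{DL} in general. Hence the renormalization theory of \cite{McM,L1} applies; see \cite{D} for a survey and \cite[\S2]{AL1} for the choice of domains. We use it in the following form.

\begin{theorem}{\bf (McMullen, Lyubich)}\label{ren}
Let $c_0$ be infinitely renormalizable of bounded type. One can choose a constant $C$, renormalization periods $1=p_0<p_1<\cdots$ with bounded ratios, numbers $s_n,\rho_n>0$ with $s_{n+1}/s_n$ and $\rho_{n+1}/\rho_n$ in $[1/C,1/2]$, and topological discs $U_n$ with $B(0,s_n/C)\subset U_n\subset B(0,Cs_n)$, so that the following hold for $|c-c_0|<\rho_n$.

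\smallskip\noindent
{\rm (R1)} The map $F_{n,c}=f_c^{p_n}$ is bounded by $Cs_n$ on the $s_n/C$-neighborhood of $U_n$, and it has a quadratic-like restriction inside $U_n$. Every limit $F_t$, $|t|<1$, of the families $z\mapsto s_n^{-1}F_{n,c_0+\rho_nt}(s_nz)$ is a family of quadratic-like maps. The map $F_0$ is infinitely renormalizable of bounded type, and the family is transverse to its hybrid class.

\smallskip\noindent
{\rm (R2)} For $0<i<p_n$ the set $f_c^i(U_n)$ misses $B(0,s_n/C)$. If $p_m$ divides $i$, this set lies in $U_m$ and has diameter at most $C2^{m-n}s_m$.
\end{theorem}

We call $F_t$ a {\it limit family}. By transversality, superattracting parameters and Misiurewicz parameters accumulate at $t=0$, and their critical relations are not persistent. The postcritical set of $F_0$, like that of $f_{c_0}$, is a Cantor set on which the map is injective.

\begin{theorem}{\bf (Lyubich \cite{L1})}\label{stat}
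Let $c_0$ be of stationary type. There are $\nu\ne0$, $|\lambda|>1$, and a family $F_t$ of quadratic-like maps defined near $t=0$, with connectedness locus $M^*$, such that:\\
1. The renormalization of $F_t$ is $F_{\lambda t}$. For $c=c_0+\nu\lambda^{-n}t$, the $n$-th renormalization of $f_c$, suitably rescaled, converges to $F_t$.\\
2. There is a quasiconformal map $\Gamma$ from a neighborhood of $c_0$ to a neighborhood of $0$ which takes $\M$ onto $M^*$ and preserves hybrid classes. Along $\M$ it satisfies $\Gamma(c)=(c-c_0)/\nu+o(|c-c_0|)$.\\
3. The sets $\lambda^n(\M-c_0)$ converge to the whole plane in the Hausdorff sense on bounded sets.
\end{theorem}

\section{Puzzles and Parapuzzles}

\head{Families of nice domains}

We will use parapuzzle pieces that are not bounded by external rays, so we list the properties that matter. Facts about moduli and holomorphic motions are recalled in the Appendix.

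\begin{definition}
A {\it family} consists of parameter domains $\Lambda\Subset\hat\Lambda$ with $\hat\Lambda$ simply connected, bounded simply connected domains $V(c)\Supset D(c)\ni0$ for $c\in\hat\Lambda$, and an integer $\tau$, with the following properties.

\smallskip\noindent
(P1) The domains $V(c)$ and $D(c)$ move under a holomorphic motion $h_c$ of the plane over $\hat\Lambda$ which fixes $0$. The hyperbolic diameter of $\Lambda$ in $\hat\Lambda$ is at most $1$.

\noindent
(P2) For $c\in\overline\Lambda$, the domain $V(c)$ is nice, and each point of $\partial V(c)\cap K_c$ eventually lands in a hyperbolic set.

\noindent
(P3) For $c\in\Lambda$, the first return time of $0$ to $V(c)$ is $\tau$, and the return domain $U_0(c)\ni0$ lies in $D(c)$.

\noindent
(P4) The function $\phi(c)=f_c^\tau(0)$ has exactly one zero in $\Lambda$, counted with multiplicity, and $\phi(c)\in\partial V(c)$ for $c\in\partial\Lambda$.

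\smallskip\noindent
The family has {\it type} $(a,b)$ if, for all $c\in\Lambda$, we have $\md(V(c)\setminus\overline{D(c)})\ge a$, and $\md(V(c)\setminus\overline U)\ge b$ for every return domain $U\neq U_0(c)$. For $b=0$ the last condition is empty.
\end{definition}

In this section $U_0(c), U_j(c)$ always denote return domains. We base $h_c$ at a point of $\Lambda$, so that it is $3$-quasiconformal for $c\in\Lambda$. By Lemma \ref{hol}, $\Lambda$ is simply connected.

No critical value of $f_c^\tau$ lies on $\partial V(c)$, since each of them enters $V(c)$. Hence the motion of $\partial V(c)$ lifts under $f_c^\tau$, and $U_0(c)$ moves holomorphically over $\Lambda$.

The other return domains persist as well. Take a point $x\notin U_0(c)$ of $V(c)$ whose first return is $0$, and continue it as $c$ varies. The orbits of $\partial V(c)$ and $\partial U_0(c)$ never hit $0$, so neither $x$ nor its intermediate iterates can cross these boundaries. They therefore avoid the critical point, and the continuation exists along every path in $\Lambda$. So we can label the non-central return domains $U_j(c)$, and the inverse branches $\psi_{j,c}:V(c)\to U_j(c)$ are holomorphic in $c$.

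\head{Children}

For a word $w=(j_1,\dots,j_k)$ in the non-central labels, of length $|w|=k\ge0$, put $\psi_{w,c}=\psi_{j_1,c}\circ\dots\circ\psi_{j_k,c}$ and
\[ \Lambda_w=\{c\in\Lambda:\phi(c)\in\psi_{w,c}(V(c))\},\qquad
\Lambda'_w=\{c\in\Lambda:\phi(c)\in\psi_{w,c}(U_0(c))\}. \]
The sets $\Lambda_w$ with a given $|w|$ are disjoint. The sets $\Lambda'_w$ are all disjoint, and their union is the set of $c\in\Lambda$ for which the critical orbit returns to $U_0(c)$. We call them the {\it children} of $\Lambda$.

\begin{lemma}\label{child}
There is a constant $a_*$ with the following property. If a family has type $(a,b)$ with $a\ge a_*$, then $\md(\Lambda_w\setminus\overline{\Lambda'_w})\ge a/3$. Moreover, $\Lambda'_w$ carries a family with $V'(c)=U_0(c)$, of type
\[ \left(\frac a{12}+\frac{|w|\,b}2,\ \frac a2\right). \]
\end{lemma}

\begin{proof}
On $\Lambda_w$ consider $\phi_w(c)=\psi_{w,c}^{-1}(\phi(c))$, which is an iterate of the critical point. Let $c\in\partial\Lambda_w$, and suppose that $\phi_w(c)\in V(c)$. If $c\in\Lambda$, then $c$ belongs to the open set $\Lambda_w$ by continuity, which is impossible. If $c\in\partial\Lambda$, then the orbit of $\phi(c)\in\partial V(c)$ enters $V(c)$, contradicting (P2). So $\phi_w(c)\in\partial V(c)$ on $\partial\Lambda_w$.

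The zeros of $\phi_w$ are the solutions of $\phi(c)=\psi_{w,c}(0)$. Any limit of the point $\psi_{w,c}(0)$ is a preimage of $0$, so by (P2) this point stays away from $\partial V(c)$ as $c\to\partial\Lambda$. By (P4) and the argument principle, there is exactly one solution. Lemma \ref{hol} now shows that
\[ \chi_w(c)=h_c^{-1}(\phi_w(c)) \]
is a $3$-quasiconformal homeomorphism from $\Lambda_w$ onto the base domain $V$. Since $\Lambda'_w\subset\chi_w^{-1}(D)$, the first assertion follows.

Let $D_1$ be the disc bounded by the equator of the annulus $V\setminus\overline D$, and let $D_1(c)=h_c(D_1)$. Write $g_c=f_c^\tau|U_0(c)$, and define
\[ \hat\Lambda'=\chi_w^{-1}(D_1),\qquad V'(c)=U_0(c),\qquad D'(c)=g_c^{-1}\big(\psi_{w,c}(D_1(c))\big). \]
For $c\in\hat\Lambda'$ the critical value of $g_c$ lies inside $\psi_{w,c}(D_1(c))$. So $D'(c)$ is a disc around $0$, and its boundary moves holomorphically together with $\partial V'(c)$ and the point $0$. Extend this motion to the plane. Since $\md(\hat\Lambda'\setminus\overline{\Lambda'_w})\ge a/6$, property (P1) holds when $a_*$ is large. Property (P2) is inherited. Properties (P3) and (P4) hold with $\phi'=\phi_w$.

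It remains to find the type. By the Gr\"otzsch inequality, the annulus between $\partial V(c)$ and $\psi_{w,c}(D_1(c))$ has modulus at least $|w|b+a/6$. Pulling back by $g_c$ halves this, which gives the first entry. Each return domain of $V'(c)$ is a component of $g_c^{-1}(\psi_{u,c}(U_0(c)))$ for some word $u$. The set $\psi_{u,c}(U_0(c))$ is surrounded in $V(c)$ by an annulus of modulus at least $a$. This gives the second entry.
\end{proof}

\begin{proposition}{\bf (Area in a parapuzzle piece)}\label{area}
There is a universal $C$ such that every family of type $(a,0)$ satisfies
\[ \area(\M\cap\Lambda)\le Ce^{-a/18}\area(\Lambda). \]
Moreover, almost every point of $\M\cap\Lambda$ lies in a child of $\Lambda$.
\end{proposition}

\begin{proof}
Let $c\in\M\cap\Lambda$. By Theorem \ref{Shi} we may assume that $c$ is hyperbolic or infinitely renormalizable. We claim that there is a connected set $Z\ni0$, with more than one point, such that the critical orbit returns to $Z$ and the forward orbit of $Z$ misses $\partial V(c)$.

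In the hyperbolic case take the Fatou component of $0$. Its orbit misses $\partial V(c)$ by (P2). In the other case take a small Julia set of a deep level. If the cycles of small Julia sets met $\partial V(c)$ at every level, their intersection would meet $\partial V(c)$. By (P2) it would then contain a hyperbolic set, contradicting Theorem \ref{LP}. This proves the claim.

The orbit of $Z$ also misses every preimage of $\partial V(c)$. Hence $Z\subset U_0(c)$, the critical orbit returns to $U_0(c)$, and $c$ lies in a child. This is the second assertion.

For the first assertion we may assume $a\ge12a_*$. Call a child {\it good} if $|w|\ge8$, and {\it bad} otherwise. The good descendants of generation $l$ are the good children of those of generation $l-1$, starting from $\Lambda$. By Lemma \ref{child} they have type $(a_l,b_l)$, where
\[ a_0=a,\quad b_0=0,\qquad a_{l+1}=a_l/12+4b_l,\qquad b_{l+1}=a_l/2. \]
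Thus $a_{l+2}\ge2a_l$, and $a_l\ge2^{\lfloor l/2\rfloor}a/12$.

Repeating the argument above, $c$ lies in a child of every good descendant that contains it, and $Z$ lies in the corresponding central domain. If all these children were good, the central domains would shrink to the point $0$, since $a_l\to\infty$. This is impossible, so $c$ lies in a bad child of some good descendant.

In a good descendant of generation $l$ we have $\area(\Lambda'_w)\le e^{-2a_l/3}\area(\Lambda_w)$. The sets $\Lambda_w$ of each length are disjoint, so the bad children occupy a proportion at most $8e^{-2a_l/3}$. Descendants of the same generation are disjoint as well. Summing over $l$ proves the proposition.
\end{proof}

\section{Beginning Geometry}

For the next three sections, fix $c_0$ of bounded type, a sequence of levels $n$ defining a limit family $F_t$, and a Misiurewicz parameter $t_*$ of that family. For large $n$, Hurwitz's theorem gives a parameter $b=c_0+\rho_n(t_*+o(1))$ at which $F_{n,b}$ has the same critical relation as $F_{t_*}$. We write $f=f_b$ and $c_k=c_k(b)$, and we let $P=\{c_k:k\ge1\}$. The $F_{n,b}$-orbit of $0$ lands on a repelling periodic point $x\in U_n$.

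All constants may depend on $c_0$ and $t_*$, but not on $n$, which is always large. We write $A\asymp B$ when $A/B$ lies between two such positive constants.

Let $m(k)$ be the largest $m\le n$ such that $p_m$ divides $k$. The $F_{n,b}$-orbit of $0$ stays in $U_n$ and does not come back near $0$. So (R2) gives
\begin{equation}\label{size}
c_k\in U_{m(k)}\qquad\text{and}\qquad |c_k|\asymp s_{m(k)}.
\end{equation}
In particular $P$ misses a disc $B(0,Rs_n)$, with $R>0$ fixed.

\begin{lemma}{\bf (Stability of the critical orbit)}\label{stable}
Given $\delta$ and $L$, there is $\epsilon>0$ such that
\[ |c_k(c)-c_k|\le\delta|c_k|\qquad\text{for }1\le k\le Lp_n\text{ and }|c-b|\le\epsilon\rho_n. \]
\end{lemma}

\begin{proof}
For small $\epsilon$, the $F_{n,c}$-orbit of $0$ stays in $U_n$ for $L$ steps. Put $m=m(k)$ and fix a large $j$.

Suppose $m+j\le n$, and let $i$ be the remainder of $k$ modulo $p_{m+j}$. By (R2), both $c_k(c)$ and $c_i(c)$ lie in $f_c^i(U_{m+j})$, a set of diameter at most $C2^{-j}s_m$. The point $c_i(c)$ is a bounded iterate of $0$ under $F_{m,c}$. By (R1) and Cauchy's estimate, it differs from $c_i$ by $O_j(\epsilon\rho_n/\rho_m)\,s_m$.

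If $m+j>n$, then $c_k(c)$ is itself a bounded iterate of $0$ under $F_{m,c}$, and the same estimate applies. Now choose $j$ and then $\epsilon$, and use (\ref{size}).
\end{proof}

Give $\Omega=B(0,20)\setminus P$ its hyperbolic metric $\sigma(z)|dz|$. Since $f^{-1}(\Omega)\subset\Omega$ and $f:f^{-1}(\Omega)\to\Omega$ is a covering, $f$ expands this metric. Call $z$ {\it $\kappa$-free} if $\dist(z,P)\ge\kappa|z|$.

\begin{lemma}{\bf (Expansion at free points)}\label{expand}
Given $\kappa,r>0$, there is $\eta>0$ with the following property. At every $\kappa$-free point with $rs_n\le|z|\le15$ we have $\sigma(z)|z|\asymp1$. If also $f(z)\in\Omega$, then $\|Df(z)\|_\sigma\ge1+\eta$.
\end{lemma}

\begin{proof}
We argue by compactness. Take a sequence of such points, with $|z|\asymp s_m$ and $m\le n$. Rescale by $|z|$ and pass to a Hausdorff limit $P_\infty$ of the rescaled sets $P$. By (\ref{size}), any bounded part of $P_\infty$ comes from the critical orbit of $F_{m-j,b}$ for some fixed $j$.

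If $n-m$ stays bounded, then $P_\infty$ is locally finite and misses $0$. If $n-m\to\infty$, the proof of Lemma \ref{stable} lets us replace $b$ by $c_0$. Bounded parts of $P_\infty$ then agree with the postcritical set of a limit of the maps $F_{m-j,c_0}$. This is a Cantor set on which an even map is injective, so it is not symmetric about $0$.

In both cases $P_\infty$ is totally disconnected, has at least two points, and does not contain $(-P_\infty)\cup\{0\}$. So the limit of the rescaled $\Omega$ is a connected hyperbolic domain, which gives the first assertion. The domain $f^{-1}(\Omega)$ misses $(-P)\cup\{0\}$, so its limit is strictly smaller. The ratio of the two hyperbolic densities, which equals $\|Df(z)\|_\sigma$, therefore stays away from $1$.
\end{proof}

\begin{lemma}\label{free}
There is $L$ with the following property. For every $u>0$ and every sufficiently small $\kappa$, a point which is not $\kappa$-free is mapped, within $Lp_n$ iterates, either to a $\kappa$-free point or into $B(x,us_n)$.
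\end{lemma}

\begin{proof}
Let $|z-c_k|<\kappa|z|$ and $m=m(k)$, so that $|z|\asymp s_m$. There is a fixed $j$ such that $Cs_{m+j}\le|z|/4$.

If $m+j\le n$, a bounded iterate of $F_{m,b}$ maps $c_k$ into $U_{m+j}$. By (R1) this iterate is uniformly Lipschitz near $c_k$. For small $\kappa$ it therefore maps $z$ into $B(0,|z|/2)$. If $m+j>n$, a bounded iterate of $F_{m,b}$ maps $c_k$ to $x$, and so maps $z$ into $B(x,us_n)$.

Repeat this as long as the image is not free. Each step of the first kind halves $|z|$, so each level $m$ occurs a bounded number of times. The total time is $O(p_0+\dots+p_n)=O(p_n)$.
\end{proof}

\section{The Holomorphic Motion}

Fix a small $r>0$. Put $B=B(0,rs_n)$, and let $E$ be the set of points whose $f$-orbit never enters $B$. For each $n$ this set moves holomorphically over some neighborhood of $b$, since $f$ is a Misiurewicz map. We need the neighborhood to have radius comparable to $\rho_n$.

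\begin{proposition}\label{motion}
Given $\delta>0$, there is $\epsilon>0$ such that $E$ has a holomorphic motion $h_c$ over $B(b,\epsilon\rho_n)$, based at $b$, with
\[ h_c\circ f=f_c\circ h_c,\qquad |h_c(z)-z|\le\delta|z|. \]
The set $h_c(E)\cap K_c$ is hyperbolic.
\end{proposition}

The proof has three steps. We cut each orbit into blocks that end at free points. We then show that the inverse branch along a block depends only slightly on $c$. Finally, these branches contract, so the perturbed orbit can be found by pulling back.

\begin{proof}
{\it Step 1: Blocks.} Let $G_c$ be a bounded iterate of $F_{n,c}$ such that $G_b$ fixes $x$. Choose a disc $D_x=B(x,vs_n)$ with $v$ so small that:
\begin{itemize}
\item $x$ is the only point of $P$ in the concentric disc $2D_x$;
\item for $|c-b|/\rho_n$ small, a branch of $G_c^{-1}$ maps $\frac12D_x$ into itself as a uniform contraction;
\item every component of $f^{-k}(D_x)$ containing $0$ lies in $B$.
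\end{itemize}
The last condition can be met uniformly in $n$. Such a component occurs only when $c_k=x$. By (\ref{size}) it is then a pullback along the critical orbit by an iterate of $F_{n-j,b}$, with $j$ fixed, and $x$ is repelling. This condition implies that $D_x$ pulls back univalently along every orbit in $E$, and that the pullbacks omit $0$.

Choose $u$ with $G_b(B(x,us_n))\subset\frac14D_x$. Then choose $\kappa$ small enough for Lemma \ref{free}, and write ``free'' for $\kappa$-free. For a free point $y$ put $D_y=B(y,\kappa|y|/2)$. This disc misses $P$, so its pullbacks are univalent and omit $0$. We take $\kappa$ so small that every $y\in\frac14D_x\setminus B(x,us_n)$ is free and has $D_y\subset\frac12D_x$. Points with $|y|\ge3$ are free too.

Let $z\in E$ with $|z|<3$. Apply $f$ once, and then apply Lemma \ref{free} if the image is not free. If this leads into $B(x,us_n)$, continue by iterating $G_b$ until the orbit leaves that disc. Unless the orbit lands on $x$, we arrive at a free point $y$. We call this piece of orbit the {\it block} of $z$. Let $\varphi_z$ be the corresponding inverse branch on $D_y$.

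\smallskip
{\it Step 2: Dependence on the parameter.} We claim that for every $\delta'>0$ there is $\epsilon>0$ such that $\varphi_z$ continues holomorphically to $|c-b|<\epsilon\rho_n$, with
\begin{equation}\label{slow}
|\varphi_{z,c}(\zeta)-\varphi_z(\zeta)|\le\delta'|z|\qquad\text{for }\zeta\in\tfrac12D_y.
\end{equation}

First consider a {\it short} branch $\varphi$. By this we mean an inverse branch of $f^k$ along the orbit of $z$, where $k\le Lp_n+1$, defined on a disc $D$ which is either $D_y$ or $D_x$. By Lemma \ref{stable} there is a fixed $\epsilon_0$ such that, for $|c-b|<\epsilon_0\rho_n$ and $i\le(L+2)p_n$, the point $c_i(c)$ never meets $\partial D$. It lies in $D$ only if $D=D_x$ and $c_i=x$. In particular no critical value of $f_c^k$ crosses $\partial D$. So $\varphi$ continues to a univalent branch $\varphi_c$ on $D$ over this parameter disc. It omits $0$, where $f_c^k$ is critical.

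We find a second omitted value. By (\ref{size}), there is a fixed $j$ such that $c_i=x$ implies $p_{n-j}\mid i$. Choose $m$ with $s_m\asymp|z|$ and $m+1<n-j$. The numbers $p_m+k$ and $p_{m+1}+k$ are not both divisible by $p_{n-j}$. So for one of $i=p_m$ and $i=p_{m+1}$ we have $c_{i+k}(c)\notin D$ throughout the parameter disc. Then $\varphi_c$ omits $c_i(c)$.

Fix $\zeta\in\frac12D$. By the Koebe theorem $|\varphi(\zeta)|\asymp|z|\asymp|c_i|$. The function
\[ c\mapsto\varphi_c(\zeta)/c_i(c) \]
omits $0$, $1$ and $\infty$ on $B(b,\epsilon_0\rho_n)$, and it has modulus comparable to $1$ at $b$. By Montel's theorem it is uniformly close to its value at $b$ when $|c-b|\le\epsilon\rho_n$ and $\epsilon$ is small. By Lemma \ref{stable}, $c_i(c)/c_i$ is close to $1$. This proves the estimate for short branches, on $\frac12D$.

A general $\varphi_z$ is either short, or is a short branch on $D_x$ composed with some $G_b^{-l}$. The maps $G_c^{-l}$ are holomorphic in $c$ and take values in $\frac12D_x$. By the Schwarz lemma they differ from $G_b^{-l}$ by $O(\epsilon s_n)$, independently of $l$. The short branch has derivative $O(|z|/s_n)$ on $\frac12D_x$, by Koebe. This proves (\ref{slow}).

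\smallskip
{\it Step 3: Pulling back.} For a free point $y\in E$ with $|y|\le12$, let $N_y$ be the $\sigma$-ball of radius $d$ about $y$. By Lemma \ref{expand} we can take $d$ so small that $N_y$ is a disc in $\frac12D_y$. Suppose $z$ is free and its block ends at $y$. Lemma \ref{expand}, applied with $\kappa/2$ and $r/2$, shows that $\varphi_z$ maps $N_y$ into the ball of radius $d/(1+\eta)$ about $z$. Take $\delta'$ small compared with $\eta d$. By (\ref{slow}), $\varphi_{z,c}$ maps $N_y$ into the ball of radius $d/(1+\eta/2)$. So it is a uniform contraction from the hyperbolic metric of $N_y$ to that of $N_z$.

Now cut the orbit of any $z\in E$ into consecutive blocks. If there are infinitely many, the compositions of their branches converge to a point $h_c(z)$. Otherwise the orbit reaches $\{|y|\ge3\}$ or lands on $x$. In the first case we continue $y$ by keeping its B\"ottcher coordinate fixed. In the second we continue $x$ as a periodic point. We then pull back by the finitely many preceding branches. In all cases $h_c(z)$ is holomorphic in $c$. By (\ref{slow}) and the Koebe theorem, $|h_c(z)-z|\le\delta|z|$ once $d$ and $\epsilon$ are small.

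For $c$ very close to $b$, depending on $n$, the usual motion of $E$ respects the same inverse branches, so it agrees with $h_c$. The identity theorem then gives $h_c\circ f=f_c\circ h_c$ on the whole parameter disc.

For injectivity we may assume $\delta\ll\kappa$. If $h_c(z)=h_c(z')$, then
\[ |f^k(z')-f^k(z)|\le3\delta|f^k(z)|\qquad\text{for all }k. \]
Suppose there are infinitely many blocks. At the end of a block, $f^k(z')$ lies in the disc of radius $3\delta|y|$ about $y=f^k(z)$. By Koebe, each pullback of this disc along the orbit of $z$ is small compared with its distance from $0$. The two preimages of a point are opposite, so these pullbacks contain the corresponding iterates of $z'$. They shrink to $z$, and hence $z'=z$. In the two remaining cases the orbits eventually coincide, because the B\"ottcher motion is injective and $x$ is repelling. They cannot merge through opposite points, so again $z'=z$.

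Finally, $h_c(E)\cap K_c$ is compact and forward invariant. Each of its points either lands on the continuation of $x$ or has infinitely many blocks. In both cases the derivatives along its orbit are unbounded. So the set is hyperbolic.
\end{proof}

\section{Parameter Area Bounds}

The next construction is due to Rivera-Letelier \cite{RL}. We include the short proof in our setting.

\begin{lemma}\label{nice}
If $r$ is small enough, then $f$ has a nice simply connected domain $V$ with $B\subset V\subset2B$ and $\partial V\subset E$.
\end{lemma}

\begin{proof}
Every pullback of $B(0,Rs_n)$ by $f^k$, $k\ge1$, is univalent and omits $0$. By the Koebe theorem, a pullback of $2B$ that meets $2B$ has diameter $O(r^2s_n/R)$. For small $r$ this is less than $rs_n/2$.

Let $O_N=\bigcup_{k\le N}f^{-k}(B)$, and let $V_N$ be its component containing $B$. Any other component of $O_N$ is a component of $f^{-1}(O_{N-1})$. So every component of $O_N$ is $V_N$ or a pullback of some $V_M$ with $M<N$. A point of $V_N\setminus B$ lies in a component of $f^{-1}(O_{N-1})$ that meets $\overline B$. By induction, such a component lies in a pullback of $2B$, and so $V_N\subset2B$.

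Let $V'=\bigcup V_N$. This is a component of the complement of $E$. Let $V$ be $V'$ with its holes filled in, so that $\partial V\subset E$. Suppose $z\in\partial V$ and $f^k(z)\in V$. The pullback $W$ of $V$ containing $z$ is the filling of a pullback $W'$ of $V'$. The set $V'$ meets $W$ and is not contained in it, since $0\notin W$. So $V'$ meets $\partial W$, and hence meets $W'$. As $W'$ is connected and misses $E$, we get $W'\subset V'$. Then $W\subset V$, contradicting $z\in\partial V$.
\end{proof}

\begin{proposition}\label{main}
For every neighborhood $N$ of $t_*$ there is $\eta>0$ such that
\[ \area\{t\in N: c_0+\rho_nt\notin\M\}\ge\eta \]
for all large $n$ in our sequence.
\end{proposition}

\begin{proof}
Fix $a$ so that the bound $Ce^{-a/18}$ of Proposition \ref{area} is at most $1/2$. We will build a family of type $(a,0)$ whose parameter domain has area comparable to $\rho_n^2$.

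We begin in the limit family. Let $x(t)$ be the repelling point, of period $q$, with $F_{t_*}^{k_0}(0)=x(t_*)$. In its linearization domain choose a point $y\ne x(t_*)$ such that $F_{t_*}^l(y)=0$. Choose $r$ small enough for Lemma \ref{nice}, and so that $B(0,3r)$ pulls back univalently to a small neighborhood of $y$. We also require that $\overline{B(0,3r)}$ miss the intermediate pullbacks, the postcritical set, and the orbit of the linearization domain along the cycle. Proposition \ref{motion}, with $\delta=1/10$, now gives a radius $\epsilon$.

Consider the functions
\[ \phi_k(t)=F_t^{k_0+kq+l}(0). \]
In the linearizing coordinate, $F_t^{k_0}(0)$ equals $A(t-t_*)^e(1+o(1))$ with $A\neq0$ and $e\ge1$, since the critical relation is not persistent. Each further $q$ iterates multiply this by the multiplier of the cycle. After rescaling $t-t_*$, the functions $\phi_k$ therefore converge to the composition of an $e$-th power, the linearizing map and $F_{t_*}^l$. It follows that for large $k$ there is a parameter domain, shrinking to $t_*$ as $k\to\infty$, on which:
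\begin{itemize}
\item $\phi_k$ is univalent onto $B(0,2.9r)$;
\item the earlier returns of the critical point stay outside $B(0,3r)$;
\item the pullback of $B(0,2.9r)$ to the critical point has diameter tending to $0$ as $k\to\infty$.
\end{itemize}

Fix a large $k$, and put $\tau=(k_0+kq+l)p_n$ and $D=B(0,\frac12e^{-a}rs_n)$. For large $n$, the three properties pass to the polynomial family. So there is a domain $\Lambda^+\subset c_0+\rho_nN$, of hyperbolic diameter at most $1$ in $\hat\Lambda=B(b,\epsilon\rho_n)$, which $\phi(c)=f_c^\tau(0)$ maps univalently onto $B(0,2.5rs_n)$. For $c\in\Lambda^+$, the pullback of this disc to $0$ lies in $D$. Also, the points $c_i(c)$ with $0<i<\tau$ avoid this disc. For $i$ not divisible by $p_n$ this follows from (R2), provided $r$ is small.

Let $V$ be the domain of Lemma \ref{nice}. Extend the motion $h_c$ of $E$ by the identity on the closure of $\frac12B$, and then to the whole plane. Put $V(c)=h_c(V)$. Then
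\[ \tfrac12B\subset V(c)\subset B(0,2.2rs_n), \]
and (P2) holds by Proposition \ref{motion}. With $D(c)=D$ and
\[ \Lambda=\{c\in\Lambda^+:\phi(c)\in V(c)\}, \]
we have a family of type $(a,0)$. The domain $\Lambda$ contains $\phi^{-1}(\frac12B)$, whose area is comparable to $\rho_n^2$ because $k$ is fixed. By Proposition \ref{area}, at least half of $\Lambda$ lies outside $\M$.
\end{proof}

\noindent{\bf Proof of Theorem A.} Every disc about $c_0$ meets both the interior and the complement of $\M$. So if the theorem fails, there are radii $r_i\to0$ along which the ratio tends to $0$ or to $1$. Choose $n$ with $\rho_n\le r_i<\rho_{n-1}$, so that $\rho_n\asymp r_i$, and pass to a limit family.

This family has a Misiurewicz parameter. By Proposition \ref{main}, the ratio cannot tend to $1$. It also has a superattracting parameter. The attracting cycle persists on a fixed disc of parameters $t$ for all large $n$, and the corresponding values of $c$ lie in $\M$. So the ratio cannot tend to $0$. \hfill$\Box$

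\section{The Limit Set}

Now let $c_0$ be of stationary type, and use the notation of Theorem \ref{stat}. If $F_{\lambda t}$ has connected Julia set, then so does $F_t$. Hence the sets $Y_n=\lambda^nM^*$ eventually increase in every bounded region. Let $Y$ be their limit, so that $\lambda Y=Y$. Put
\[ X_n=\nu^{-1}\lambda^n(\M-c_0). \]
We prove Theorem B with $\M_\infty=\nu Y$.

\medskip\noindent{\bf Proof of Theorem B.} The maps
\[ \Gamma_n(t)=\lambda^n\Gamma(c_0+\nu\lambda^{-n}t) \]
are uniformly quasiconformal and take $X_n$ onto $Y_n$ in bounded regions. On $X_n$ they satisfy $\Gamma_n(t)=t+o(1)$, and $X_n$ becomes dense. So $\Gamma_n$ converges locally uniformly to the identity.

In a bounded region, the area of $Y\setminus Y_n$ tends to zero. By Lemma \ref{meas}, the area of its preimage under $\Gamma_n$ also tends to zero, and $\Gamma_n^{-1}(Y)$ converges to $Y$ in measure. Hence $X_n=\Gamma_n^{-1}(Y_n)$ converges to $Y$ in measure. This is part 1. The same maps show that $Y_n$ becomes dense, so $Y$ is dense.

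Let $N$ be a disc not contained in $Y$. For large $k$ it meets $Y_k$, so it meets $\partial Y_k$. Discs about $0$ also meet $\partial Y_k$, since $c_0\in\partial\M$. In either case, after multiplying by $\lambda^{-k}$ we may assume that $N$ is close to $0$ and meets $\partial M^*$.

Superattracting and Misiurewicz parameters accumulate at every point of $\partial\M$. Applying $\Gamma$, we find both kinds in $N$. A superattracting parameter is an interior point of $Y$, so $\area(N\cap Y)>0$. This proves part 2. By Theorem \ref{stat}, the limit families of (R1) are the family $F_t$ up to linear changes of $z$ and $t$. So Proposition \ref{main} applies at the Misiurewicz parameter. It bounds $\area(N\setminus X_n)$ from below along a subsequence. By part 1 we get $\area(N\setminus Y)>0$, which proves part 3. \hfill$\Box$

\section{Sparseness at the Fibonacci Parameter}

We use the notation of \cite{W}. The central puzzle pieces are $V_0^n$, the off-critical pieces are $V_1^n$, and $g_n$ is the return map to $V_0^{n-1}$. The parapuzzle pieces around the Fibonacci parameter $c_{fib}$ are $P^n\subset Q^n\subset P^{n-1}$. We need the following facts from \cite{W}; see also \cite{L2}.

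\begin{itemize}
\item The piece $V_0^{n-1}$ moves holomorphically over $P^{n-1}$. Over $Q^n$ we have $g_{n-1}(0)\in V_1^{n-1}$. Over $P^n$ the return time of $0$ to $V_0^{n-1}$ is constant, and $g_n(0)$ winds once around $\partial V_0^{n-1}$ as $c$ goes around $\partial P^n$.
\item The moduli of $Q^n\setminus P^n$ and of $V_0^{n-2}\setminus V_1^{n-1}$ tend to infinity, the latter uniformly on $P^n$.
\item After affine rescaling, $P^n$ and $\partial P^n$ converge to the filled Julia set and the Julia set of $z^2-1$. The point $c_{fib}$ tends to $-1$, and the zero of $c\mapsto g_n(0)$ tends to $0$.
\end{itemize}

\noindent{\bf Proof of Theorem C.} Take $\Lambda=P^n$, $\hat\Lambda=Q^n$ and $V=V_0^{n-1}$. Let $D$ be the component of $g_{n-1}^{-1}(V_1^{n-1})$ containing $0$. The points of $\partial V\cap K_c$ are preimages of a repelling fixed point. So the first two facts give a family of type $(a(n),0)$ with $a(n)\to\infty$. By Lemma \ref{child} and Proposition \ref{area}, the children of $P^n$ cover almost all of $\M\cap P^n$, and $\M$ occupies a proportion at most $\epsilon_n\to0$ of each child.

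Given a small $r$, choose $n$ so that $B(c_{fib},r)$ lies in $P^n$ but not in $P^{n+1}$. We claim that every child $\Lambda'_w$ meeting this disc has diameter $O(r)$.

If $c_{fib}\notin\Lambda_w$, an annulus of large modulus separates the child from $c_{fib}$, and the claim follows. Only two words remain. One is the one-letter word given by $V_1^n$, whose child is $P^{n+1}$. By the third fact, $P^{n+1}$ contains a disc about $c_{fib}$ of radius comparable to its diameter. So $\diam P^{n+1}=O(r)$. The other is the empty word. Its child contains the zero of $g_n(0)$ and has diameter $o(\diam P^n)$. By the third fact, its distance from $c_{fib}$ is comparable to $\diam P^n$. If it meets our disc, then $\diam P^n=O(r)$. This proves the claim.

The children are disjoint, so those meeting the disc have total area $O(r^2)$. Hence $\area(\M\cap B(c_{fib},r))=O(\epsilon_nr^2)$. \hfill$\Box$

\appendix
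\section{Geometry of Sets in the Plane}

\head{Annuli}

The modulus of $\{r_1<|z|<r_2\}$ is $\log(r_2/r_1)$. Moduli of nested annuli are superadditive (Gr\"otzsch), and a $K$-quasiconformal map changes a modulus by a factor of at most $K$. For topological discs $D\Subset V$,
\[ \area(D)\le e^{-2\md(V\setminus\overline D)}\area(V). \]
When this modulus is large, $D$ has small hyperbolic diameter in $V$, and its Euclidean diameter is small compared with its distance from $\partial V$. If $g:U\to V$ is a double branched covering of discs and $D'$ is a component of $g^{-1}(D)$, then $\md(U\setminus\overline{D'})\ge\frac12\md(V\setminus\overline D)$.

\head{Holomorphic motions}

By S\l odkowski's theorem \cite{Sl}, a holomorphic motion over a simply connected domain extends to the whole plane. The dilatation of $h_c$ is at most $\exp(d)$, where $d$ is the hyperbolic distance from $c$ to the base point. If $\phi$ is holomorphic, then $c\mapsto h_c^{-1}(\phi(c))$ is locally quasiregular or constant, and its dilatation at $c$ is at most that of $h_c$; see \cite{L2,ALS}.

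\begin{lemma}\label{hol}
Let $h_c$ be a holomorphic motion of the plane over $\hat\Lambda$ fixing $0$, and let $V\ni0$ be a bounded simply connected domain. Let $O\Subset\hat\Lambda$ be open and let $\phi$ be a polynomial. Suppose that $\phi(c)\in h_c(V)$ on $O$, that $\phi(c)\in\partial h_c(V)$ on $\partial O$, and that $\phi$ has exactly one zero in $O$, counted with multiplicity. Then $\chi(c)=h_c^{-1}(\phi(c))$ is a homeomorphism from $O$ onto $V$. It is $K$-quasiconformal if every $h_c$, $c\in O$, is.
\end{lemma}

\begin{proof}
The map $\chi$ is proper and quasiregular, so it has positive degree on each component of $O$. Counting preimages of $0$ shows that the total degree is one.
\end{proof}

\begin{lemma}\label{meas}
Let $\Gamma_n$ be uniformly quasiconformal maps converging locally uniformly to the identity, and let $A$ and $A_n$ be measurable subsets of a fixed disc. If $\area(A_n)\to0$, then $\area(\Gamma_n^{-1}(A_n))\to0$. Moreover, $\Gamma_n^{-1}(A)$ converges to $A$ in measure.
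\end{lemma}

\begin{proof}
The first statement follows from the uniform H\"older distortion of area \cite{As}. The second is clear for a finite union of discs. The general case follows by approximating $A$ with such unions and using the distortion of area again.
\end{proof}

\end{document}
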